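\documentclass{amsart}

\usepackage{amssymb}
\usepackage{bm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bw}{\bm{w}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Blow-up for NLS system without mass-resonance or symmetry]{Finite time blow-up for the quadratic nonlinear Schr\"odinger system in $\R^5$ without mass-resonance, symmetry, or finite variance}
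\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the system
\[
i\partial_t u+\Delta u=v\overline u,\qquad i\partial_t v+\kappa\Delta v=u^2\qquad\text{in }\R^5
\]
for an arbitrary $\kappa>0$. We prove that every $H^1$ solution below the ground state with negative virial functional blows up in finite time in both time directions. No symmetry or spatial decay is assumed. Together with the known scattering results, this completes the classification of the dynamics below the ground state. We also prove that the ground state traveling waves are unstable by blow-up, and that the kinetic energy of every global solution, of any size, is bounded in time average. For $\kappa\neq1/2$ the system is not Galilean invariant, and the motion of the solution produces a term of leading order and indefinite sign in the virial identity. We remove this term by splitting the solution into moving clusters of mass and taking, on each cluster, the virial orthogonal to its own momentum.
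\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

This paper concerns the Cauchy problem
\begin{equation}
\label{NLS}\tag{NLS}
\begin{cases}
i\partial_t u+\Delta u=v\overline u,\\
i\partial_t v+\kappa\Delta v=u^2,\\
(u,v)(0)=\bu_0\in H^1(\R^5)\times H^1(\R^5),
\end{cases}
\end{equation}
where $\kappa>0$ and $\bu=(u,v)$ takes values in $\mathbb C^2$. Systems of this type model Raman amplification in plasmas \cite{CCO09}. The scaling $\bu\mapsto\lambda^2\bu(\lambda^2t,\lambda x)$ maps solutions to solutions and preserves the $\dot H^{1/2}$ norm. Put
\[
L(\bu):=\|\nabla u\|_{L^2}^2+\frac\kappa2\|\nabla v\|_{L^2}^2,\qquad N(\bu):=\re\int_{\R^5}u^2\overline v\,dx.
\]
The flow conserves
\begin{align}
\tag{Mass} M(\bu)&:=\|u\|_{L^2}^2+\|v\|_{L^2}^2,\\
\tag{Energy} E(\bu)&:=L(\bu)+N(\bu),\\
\tag{Momentum} P(\bu)&:=\im\int_{\R^5}\Big(\overline u\nabla u+\frac12\overline v\nabla v\Big)dx.
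\end{align}
Hayashi, Ozawa, and Tanaka \cite{HOT13} proved local well-posedness in $H^1\times H^1$. We denote the maximal lifespan by $(-T_-,T_+)$. At a finite endpoint $L(\bu(t))$ tends to infinity, and we say that the solution blows up. They also constructed ground states, that is, nontrivial solutions of least action of
\begin{equation}
\label{SE}
-\phi+\Delta\phi=\phi\psi,\qquad-2\psi+\kappa\Delta\psi=\phi^2 .
\end{equation}
We fix a ground state $(\phi,\psi)$ and define the threshold and the virial functional by
\[
\cE:=M(\phi,\psi)E(\phi,\psi),\qquad K(\bu):=L(\bu)+\frac54N(\bu).
\]
When $M(\bu_0)E(\bu_0)<\cE$, one expects scattering if $K(\bu_0)\ge0$ and blow-up if $K(\bu_0)<0$.

The scattering half is now known. Hamano \cite{Ham18} proved it under the mass-resonance condition $\kappa=1/2$, which is the only case where \eqref{NLS} is Galilean invariant. For $\kappa\ne1/2$, Hamano, Inui, and Nishimura \cite{HIN21} proved it for radial data, and they identified the momentum as the obstruction for general data. Wang and Yang \cite{WY19} treated non-radial data for $\kappa$ near $1/2$. Recently, Inui and Nishimura \cite{IN26} settled the general case.

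The blow-up half has been less complete. For $\kappa=1/2$, blow-up is known for data that are radial or have finite variance, while general data blow up in finite or infinite time \cite{HOT13,Ham18}. For $\kappa\neq1/2$, blow-up was proved by Inui, Kishimoto, and Nishimura \cite{IKN20} for radial data, and by Dinh and Forcella \cite{DF21} for a class of cylindrically symmetric data. See \cite{ND26} for radial data in four dimensions. We know of no blow-up result without symmetry when $\kappa\ne1/2$. The convexity argument of Glassey \cite{Gla77} fails in this case, and the problem was open even for data with negative energy and finite variance; see the introduction of \cite{NP20}.

For the single equation, finite time blow-up without symmetry or finite variance was conjectured by Holmer and Roudenko \cite{HR10}. It was proved very recently by Yang \cite{Yan26} for the cubic equation in $\R^3$, and by Liu and Yang \cite{LY26} for critical regularity $0<s_c\le1/2$. Their proofs use that the mass current is a positive multiple of the momentum density. For \eqref{NLS}, this holds only if $\kappa=1/2$.

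\subsection{Main results}

Our first result is the blow-up half of the dichotomy, for all $\kappa$ and all data.

\begin{theorem}
\label{thm:main}
Let $\kappa>0$. Assume that $\bu_0\in H^1\times H^1$ satisfies
\[
M(\bu_0)E(\bu_0)\le(1-\delta)\cE\quad\text{for some }\delta\in(0,1],\qquad K(\bu_0)<0 .
\]
Then the solution blows up in finite time in both time directions, and
\[
T_++T_-\le C(\kappa,\delta)M(\bu_0)^2 .
\]
In particular, this holds with $\delta=1$ for every nonzero $\bu_0$ with $E(\bu_0)\le0$.
\end{theorem}

Combining this with \cite[Theorem 1.1]{IN26}, which is statement (1) below, we obtain the full classification.

\begin{corollary}
Let $\kappa>0$, $\bu_0\in H^1\times H^1$, and $M(\bu_0)E(\bu_0)<\cE$.
\begin{enumerate}
\item If $K(\bu_0)\ge0$, the solution is global and scatters in both time directions.
\item If $K(\bu_0)<0$, the solution blows up in finite time in both time directions.
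\end{enumerate}
\end{corollary}

Theorem \ref{thm:main} is the zero velocity case of a criterion attached to traveling waves. We call $(\omega,c)\in\R\times\R^5$ \emph{admissible} if
\[
\omega>\max\Big\{\frac{|c|^2}4,\frac{|c|^2}{8\kappa}\Big\}.
\]
For such a pair we set
\begin{gather*}
Q_{\omega,c}:=L+\omega M-c\cdot P,\qquad S_{\omega,c}:=Q_{\omega,c}+N=E+\omega M-c\cdot P,\\
\mu_{\omega,c}:=\inf\{S_{\omega,c}(\bw):\ 0\ne\bw\in H^1\times H^1,\ 2Q_{\omega,c}(\bw)+3N(\bw)=0\}.
\end{gather*}
Fukaya, Hayashi, and Inui \cite{FHI24} showed that this infimum is attained. A minimizer $\Phi=(\Phi_1,\Phi_2)$ gives the traveling wave $(e^{i\omega t}\Phi_1(x-ct),e^{2i\omega t}\Phi_2(x-ct))$. If $\kappa\ne1/2$ and $c\neq0$, no symmetry of the system reduces it to a standing wave.

\begin{theorem}
\label{thm:boost}
Let $\kappa>0$ and let $(\omega,c)$ be admissible. If $\bu_0\in H^1\times H^1$ satisfies
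\begin{equation}
\label{well}
S_{\omega,c}(\bu_0)<\mu_{\omega,c},\qquad Q_{\omega,c}(\bu_0)>3\mu_{\omega,c},
\end{equation}
then the solution blows up in finite time in both time directions.
\end{theorem}

\begin{corollary}[Strong instability of traveling waves]
\label{cor:inst}
Let $\kappa>0$, let $(\omega,c)$ be admissible, and let $\Phi$ be a minimizer for $\mu_{\omega,c}$. For every $s>1$, the solution with initial data $s\Phi$ blows up in finite time in both time directions.
\end{corollary}

For the strong instability of standing waves with $\kappa=1/2$, see Dinh \cite{Din18}. Our last result is an a priori estimate which involves no threshold.

\begin{theorem}
\label{thm:apriori}
Let $\kappa>0$. There exist $C_1,C_2>0$, depending only on $\kappa$, such that every $H^1\times H^1$ solution of \eqref{NLS} satisfies
\begin{equation}
\label{apriori}
\int\alpha(t)^2L(\bu(t))\,dt\le C_1E(\bu_0)\int\alpha(t)^2dt+C_2M(\bu_0)^3\int\alpha'(t)^2dt
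\end{equation}
for all real Lipschitz functions $\alpha$ with compact support in $(-T_-,T_+)$. In particular, if $T_+=\infty$, then
\[
\sup_{t\ge0}\int_t^{t+1}L(\bu(s))\,ds<\infty,\qquad\limsup_{T\to\infty}\frac1T\int_0^TL(\bu(t))\,dt\le C_1E(\bu_0).
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:apriori} shows that no solution has $\|\nabla\bu(t)\|_{L^2}\to\infty$ as $t\to\infty$. It does not exclude growth along a sequence of times for data outside the sets \eqref{well}.
\end{remark}

\begin{remark}
We use $s_c=1/2$ twice. The nonlinearity is negligible wherever the mass of balls is small compared with their radius, and it is $L^2$-critical on hyperplanes. Our proof does not cover dimensions four and six.
\end{remark}

\subsection{Difficulty of Proof}

Let $\rho$, $j$, and $p$ be the mass density, the mass current, and the momentum density. If $X(t)$ is the center of mass, the boosted virial identity of \cite{HIN21} reads
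\begin{equation}
\label{boosted}
\frac d{dt}\int(x-X(t))\cdot p\,dx=2K-X'(t)\cdot P,\qquad X'=\frac1M\int j\,dx .
\end{equation}
If $\kappa=1/2$, then $j=2p$ and the last term has the right sign for blow-up. Otherwise it has no sign. Inui and Nishimura \cite{IN26}, following Pausader \cite{Pau10}, remove it by projecting $x-X(t)$ onto $P^\perp$. Their solution is a critical element, so it has a single center and a single conserved momentum.

A solution with $K<0$ has no such compactness. It may split into many pieces of different sizes, which move in different directions and exchange mass and momentum. Each piece contributes a term like the last one in \eqref{boosted}, and the sum of these terms can be of the same order as $L$. So the projection has to depend on space and time. There is a second difficulty. The density $\re(u^2\overline v)$ has no sign, and its $L^1$ norm is not controlled by $L$ and $E$. Hence the divergence of the multiplier has to be exactly constant wherever the solution is large.

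We proceed as follows. We call clusters the connected components of the superlevel sets of $\sup_RR^{-1}\int_{B(x,R)}\rho$. The nonlinearity is negligible outside them. We cover the clusters by balls of variable radius. On each ball we build a small vector field whose gradient is the identity on the clusters, and a partition of unity which is constant on each cluster. The direction to be projected out is chosen on each ball by a penalized minimization, so that it never has to be differentiated. Apart from small terms, two errors remain. One is the energy between two level sets. The other is the difference between the mean momenta of the clusters at two levels, which is a martingale increment. Both become small after averaging over many levels. Finally, a sharp anisotropic Gagliardo--Nirenberg inequality on each cluster shows that the resulting transverse virial is negative.

The one-dimensional building block in Section \ref{sec:line} is Yang's slope-constrained projection \cite{Yan26}, together with his estimate for the associated maximal function. We average it differently, and we replace its monotonicity in time, which is of no use here, by a weighted bound. The transverse scaling in Section \ref{sec:var} comes from \cite{IN26}. A radius depending on the mass density is also used, for a scattering problem, by Su and Zhao \cite{SZ26}.

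\section{Proof}

\subsection{Preparation of the proof}

\begin{notation}
The constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $\kappa$. Balls are open, $\cM$ is the Hardy--Littlewood maximal operator, and $0/0=0\cdot\infty=0$. For a unit vector $e$, let $\Pi_e$ be the orthogonal projection onto $e^\perp$. We write $|\bu|^2=|u|^2+|v|^2$ and $|\nabla\bu|^2=|\nabla u|^2+|\nabla v|^2$, and we use the densities
\begin{gather*}
\rho:=|\bu|^2,\qquad\widetilde\rho:=|u|^2+\frac\kappa2|v|^2,\qquad n:=\re(u^2\overline v),\\
p:=\im\Big(\overline u\nabla u+\frac12\overline v\nabla v\Big),\qquad j:=2\im(\overline u\nabla u+\kappa\overline v\nabla v),\\
\ell_{ik}:=\re\Big(\partial_i\overline u\,\partial_ku+\frac\kappa2\partial_i\overline v\,\partial_kv\Big).
\end{gather*}
The norm of $L^2(\rho\,dx)$ is denoted by $\|\cdot\|_\rho$. We often omit the argument $\bu(t)$ of a functional.
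\end{notation}

The matrix $\ell$ is symmetric and nonnegative, $L=\int\tr\ell$, and
\begin{equation}
\label{pointwise}
|p|+|j|+|\nabla\widetilde\rho|\lesssim|\bu||\nabla\bu|,\qquad(e\cdot p)^2\lesssim\rho\,(e\cdot\ell e).
\end{equation}

A nonzero solution on a compact interval $I$ is called \emph{regular} if it belongs to $C^\infty(I;H^k\times H^k)$ for all $k$. The nonlinearity is a polynomial, so higher regularity persists as long as the $H^1$ solution exists. By continuous dependence, on any compact subinterval $I$ of its lifespan a nonzero solution is the limit in $C(I;H^1\times H^1)$ of regular solutions; see \cite{Caz03,HOT13}. In the rest of this subsection, $\bu$ is a regular solution on $I$.

A direct computation gives the local conservation laws
\begin{equation}
\label{local}
\partial_t\rho+\dv j=0,\qquad\partial_tp+2\dv\ell+\frac12\nabla n=\frac12\nabla\Delta\widetilde\rho .
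\end{equation}
Let $Y$ be a compactly supported Lipschitz vector field on $I\times\R^5$ such that $\nabla Y(t,\cdot)$ is Lipschitz for each $t$. Then $\int Y\cdot p$ is Lipschitz in $t$, and for a.e.\ $t$,
\begin{equation}
\label{virial}
\frac d{dt}\int Y\cdot p=\int\Big(\partial_tY\cdot p+2\tr(\ell\,\nabla Y)+\frac12n\dv Y+\frac12\nabla\dv Y\cdot\nabla\widetilde\rho\Big).
\end{equation}

At each time we define
\begin{gather*}
\Theta(x):=\sup_{R>0}\frac1R\int_{B(x,R)}\rho,\qquad g(x):=\sup_{R>0}\frac{\int_{B(x,R)}|\bu||\nabla\bu|}{\int_{B(x,R)}\rho},\\
h:=|\nabla\bu|^2+(\cM|\nabla\bu|)^2+g^2\rho .
\end{gather*}
The function $\Theta$ is positive and lower semicontinuous in $(t,x)$. It is Lipschitz in $x$, because $\nabla\rho\in L^1\cap L^\infty$. It tends to $0$ as $|x|\to\infty$, uniformly on $I$, because $\rho$ does and the mass is finite.

\begin{lemma}
\label{lem:max}
We have
\[
\int h\lesssim L,\qquad|\bu|^3\lesssim\Theta^{1/2}h,\qquad|\nabla\Theta|\le2g\Theta\quad\text{a.e.}
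\]
\end{lemma}

\begin{proof}
The function $g$ is the centered maximal function of $|\nabla\bu|/|\bu|$ for the measure $\rho\,dx$. For any Radon measure, the centered maximal operator is bounded on $L^2$ with a constant depending only on the dimension \cite[Theorem 2.19]{Mat95}. This gives the first bound. For the second, we argue as Hedberg \cite{Hed72}. Comparing $\bu(x)$ with its mean over $B(x,R)$, we get
\[
|\bu(x)|\lesssim R\,\cM|\nabla\bu|(x)+R^{-2}\Theta(x)^{1/2},
\]
and we optimize in $R$. Finally, the supremum defining $\Theta(x)$ is attained at some $R$. If $\Theta$ is differentiable at $x$, then $\nabla\Theta(x)=R^{-1}\int_{B(x,R)}\nabla\rho$. This gives the third bound.
\end{proof}

\begin{definition}
For $a>0$, let $\Omega_a:=\{x:\Theta(x)>a\}$. The connected components of this bounded open set are called its \emph{clusters}. Let $\cH_a$ be the closed subspace of $L^2(\rho\,dx;\R^5)$ consisting of the fields which are constant on each cluster of $\Omega_a$. Let $\xi_a$ be the orthogonal projection of $p/\rho$ onto $\cH_a$. Thus $\xi_a=\int_Up/\int_U\rho$ on a cluster $U$, and $\xi_a=p/\rho$ outside $\Omega_a$.
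\end{definition}

For $\eta\in(0,1)$ and $0<a<b$, all our errors will be bounded by
\begin{equation}
\label{eps}
\eps(a,b):=\sqrt\eta\,L+\sqrt L\,\Big(\int_{\Omega_a\setminus\Omega_b}h+\|\xi_b-\xi_a\|_\rho^2\Big)^{1/2}.
\end{equation}

\begin{lemma}[Averaging over levels]
\label{lem:average}
If $0<a_0<\dots<a_{k_0}$ and $k_0\ge1/\eta$, then at each time
\[
\frac1{k_0}\sum_{k=1}^{k_0}\eps(a_{k-1},a_k)\lesssim\sqrt\eta\,L .
\]
\end{lemma}

\begin{proof}
The sets $\Omega_{a_{k-1}}\setminus\Omega_{a_k}$ are disjoint. Each cluster of $\Omega_{a_k}$ lies in a cluster of $\Omega_{a_{k-1}}$, so $\cH_{a_{k-1}}\subset\cH_{a_k}$. Hence the increments $\xi_{a_k}-\xi_{a_{k-1}}$ are mutually orthogonal. The sum over $k$ of the parentheses in \eqref{eps} is therefore at most $\int h+\|p/\rho\|_\rho^2\lesssim L$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Variational argument}
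\label{sec:var}

Let $(\omega,c)$ be admissible. We drop the indices from $Q_{\omega,c}$, $S_{\omega,c}$, and $\mu_{\omega,c}$. For a unit vector $e$ and $\bw\in H^1\times H^1$, put
\[
L_e^\perp(\bw):=\int\tr(\Pi_e\ell),\qquad\Lambda_e(\bw):=\int\big(e\cdot\ell e+\omega\rho-|c|\,e\cdot p\big),
\]
where the densities are those of $\bw$. By completing squares, we see that
\begin{equation}
\label{positive}
e\cdot\ell e+\omega\rho-|c|\,e\cdot p\ge\omega_0\rho,\qquad\tr\ell+\omega\rho-c\cdot p\ge\omega_0\rho
\end{equation}
pointwise, where $\omega_0:=\omega-\max\{|c|^2/4,|c|^2/(8\kappa)\}>0$. Likewise, $Q^{1/2}$ is equivalent to the $H^1$ norm. Since $S=Q/3$ when $2Q+3N=0$, the Sobolev inequality gives $\mu>0$.

\begin{lemma}
\label{lem:GN}
For all $\bw\in H^1\times H^1$ and all unit vectors $e$,
\begin{align}
|N(\bw)|&\le2\mu^{-1/2}\big(Q(\bw)/3\big)^{3/2},\label{GN1}\\
|N(\bw)|&\le\big(\Lambda_e(\bw)/\mu\big)^{1/2}L_e^\perp(\bw).\label{GN2}
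\end{align}
\end{lemma}

\begin{proof}
Changing the sign of the second component if necessary, we may assume $N(\bw)<0$. For $s=2Q(\bw)/(3|N(\bw)|)$, the pair $s\bw$ satisfies the constraint defining $\mu$. Hence $\mu\le s^2Q(\bw)/3$, which is \eqref{GN1}.

By rotation invariance, $\mu$ depends only on $\omega$ and $|c|$. So for \eqref{GN2} we may assume that $c=|c|e$ and that $e$ is the first basis vector. Then $Q=\Lambda_e+L_e^\perp$. The scaling $\bw\mapsto\lambda^2\bw(x_1,\lambda x')$, where $x'\in\R^4$, preserves $\Lambda_e$ and multiplies $L_e^\perp$ and $N$ by $\lambda^2$. We take $\lambda^2=2\Lambda_e(\bw)/L_e^\perp(\bw)$ and apply \eqref{GN1}.
\end{proof}

\begin{lemma}
\label{lem:trap}
If $\bu_0$ satisfies \eqref{well}, then so does $\bu(t)$ throughout the lifespan, and $L(\bu(t))\gtrsim\mu^{4/5}M(\bu_0)^{-1/5}$.
\end{lemma}

\begin{proof}
By \eqref{GN1}, $Q=3\mu$ implies $S\ge\mu$. Since $S$ is conserved, \eqref{well} persists by continuity. Then $2\mu<Q-S=|N|\lesssim M^{1/4}L^{5/4}$ by the Gagliardo--Nirenberg inequality.
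\end{proof}

\begin{lemma}
\label{lem:ground}
We have $\mu_{1,0}=2\cE^{1/2}$. Moreover, $K(\bw)<0$ implies $M(\bw)L(\bw)>5\cE$.
\end{lemma}

\begin{proof}
The ground state satisfies $K=0$ and $2Q_{1,0}+3N=0$. Hence $E(\phi,\psi)=M(\phi,\psi)=\cE^{1/2}$ and $\mu_{1,0}\le2\cE^{1/2}$. It is known that $(\phi,\psi)$ minimizes $E+M$ among the nonzero pairs with $K=0$; see \cite[Section 2.2]{HIN21}. The scaling $\lambda^2\bw(\lambda x)$ preserves this constraint and changes $E+M$ into $\lambda E+\lambda^{-1}M$. Minimizing in $\lambda$, we find $ML=5ME\ge5\cE$ for every nonzero pair with $K=0$. If $N(\bw)<0$, we apply this to $s\bw$ with $s=4L/(5|N|)$. We obtain
\[
|N|\le\frac45L\Big(\frac{ML}{5\cE}\Big)^{1/4}\le4\cE^{-1/4}\Big(\frac{L+M}6\Big)^{3/2},
\]
where the second step is the arithmetic--geometric mean inequality. The first inequality proves the claim about $K$. The second shows that $Q_{1,0}\ge6\cE^{1/2}$ for every nonzero pair with $2Q_{1,0}+3N=0$. Thus $\mu_{1,0}\ge2\cE^{1/2}$.
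\end{proof}

\subsection{A multiplier on the line}
\label{sec:line}

Steps 1 and 2 of the next proof follow Yang \cite[Lemmas 2.1 and 2.2]{Yan26}.

\begin{lemma}
\label{lem:line}
Let $\lambda>0$ and let $I$ be a compact interval. Let $\varrho\ge0$, $\jmath$, and $f$ be smooth real functions with compact support in $I\times\R$. Assume that
\[
\partial_t\varrho+\partial_s\jmath=f,\qquad|\jmath|\le\varrho^{1/2}d_1,\qquad|\partial_s\varrho|\le\varrho^{1/2}d_2,
\]
where $d_1(t),d_2(t)\in L^2(\R)$. Then there is a Lipschitz function $z$ on $I\times\R$, with $\partial_sz(t,\cdot)$ Lipschitz for each $t$, which has the following properties. All norms are taken in $s$.
\begin{itemize}
\item[(a)] $|z|\lesssim\lambda\|\varrho\|_{L^1}$ and $|\partial_sz|\lesssim1$.
\item[(b)] If $\lambda\|\varrho(t)\|_{L^\infty}\le1/2$, then $z(t,\cdot)\equiv0$.
\item[(c)] If $\lambda\int_{s-R}^{s+R}\varrho(t,\cdot)\ge4R$ for some $R>0$, then $\partial_sz(t,s)=1$.
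\item[(d)] $\int|\partial_s^2z|^2\varrho\,ds\lesssim\|d_2\|_{L^2}^2$.
\item[(e)] $\int|\partial_tz|^2\varrho\,ds\lesssim\|d_1\|_{L^2}^2+\lambda^2\|\varrho\|_{L^1}\|f\|_{L^1}^2$ for a.e.\ $t$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1. Convex envelopes.} We suppress $t$ and set
\[
F(s):=\int_{-\infty}^s\varrho,\qquad\Sigma(s,k):=2\int_0^1(1-\tau)\varrho(s+\tau k)\,d\tau,\qquad\sigma(s):=\sup_{k\in\R}\Sigma(s,k).
\]
The function $\sigma$ is Lipschitz on $I\times\R$ and tends to $0$ as $|s|\to\infty$, uniformly on $I$. Also, $\varrho\le\sigma\le\|\varrho\|_{L^\infty}$. For $\nu>0$, let $H_\nu(s):=s^2/2-\nu\int_{-\infty}^sF$, and let $H_\nu^{**}$ be its convex envelope. By Taylor's formula,
\[
H_\nu(s+k)-H_\nu(s)-kH_\nu'(s)=\frac{k^2}2\big(1-\nu\Sigma(s,k)\big).
\]
We have $H_\nu^{**}(s)=H_\nu(s)$ exactly when the tangent at $s$ lies below the graph. Therefore
\[
O_\nu:=\{H_\nu^{**}<H_\nu\}=\{\nu\sigma>1\}.
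\]
The envelope is affine on each component $(s_1,s_2)$ of $O_\nu$, and it is tangent to $H_\nu$ at each point outside $O_\nu$. In particular, $H_\nu'(s_1)=H_\nu'(s_2)$, that is,
\begin{equation}
\label{component}
\nu\int_{s_1}^{s_2}\varrho=s_2-s_1 .
\end{equation}
Thus $z_\nu(s):=s-(H_\nu^{**})'(s)$ equals $\nu F$ outside $O_\nu$ and has slope one on $O_\nu$. By \eqref{component},
\begin{equation}
\label{znu}
z_\nu(s)=\int_{-\infty}^s\big(\one_{\{\nu\sigma>1\}}+\nu\varrho\one_{\{\nu\sigma\le1\}}\big),\qquad0\le z_\nu\le\nu\|\varrho\|_{L^1}.
\end{equation}

\emph{Step 2. The derivative of $\sigma$.} We claim that
\begin{equation}
\label{sigma}
|\sigma'|\lesssim\sigma^{1/2}\cM d_2\quad\text{a.e.}
\end{equation}
Let $\sigma$ be differentiable at $s$, and let $k$ maximize $\Sigma(s,\cdot)$. Then $\sigma'(s)=\partial_s\Sigma(s,k)$. If $k=0$, this equals $\varrho'(s)$, and we use $d_2\le\cM d_2$ a.e. If $k\ne0$, let $\overline\varrho$ be the mean of $\varrho$ between $s$ and $s+k$. Integration by parts gives
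\[
0=\partial_k\Sigma=\frac2k\big(\overline\varrho-\sigma(s)\big),\qquad\partial_s\Sigma=\frac2k\big(\overline\varrho-\varrho(s)\big).
\]
Hence $\sigma(s)=\overline\varrho=\varrho(s')$ for some $s'$ between $s$ and $s+k$. Since $|\partial_s\varrho^{1/2}|\le d_2$, we get $0\le\sigma(s)^{1/2}-\varrho(s)^{1/2}\lesssim|k|\cM d_2(s)$. This proves \eqref{sigma}.

\emph{Step 3. The time derivative of $z_\nu$.} We have
\[
(H_\nu^{**})'(s)=\sup_{s_1\le s}\ \inf_{s_2\ge s}\frac{H_\nu(s_2)-H_\nu(s_1)}{s_2-s_1},
\]
where the quotient means $H_\nu'(s)$ if $s_1=s_2$. Indeed, the tangent to the envelope at $s$ lies below $H_\nu$, and it touches $H_\nu$ at some point $\le s$ and at some point $\ge s$. It follows that $|z_\nu(t,s)-z_\nu(t',s)|\le\nu\|F(t)-F(t')\|_{L^\infty}$. So $z_\nu$ is Lipschitz on $I\times\R$. The same formula shows that it is continuous in $\nu$.

Fix an interior time $t$ at which $\partial_tz_\nu(t,s)$ exists for a.e.\ $s$. Almost every $t$ has this property. The nonnegative function
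\[
H_\nu-H_\nu^{**}=\int_{-\infty}^s(z_\nu-\nu F)
\]
is differentiable in time at $(t,s)$ for every $s$, by dominated convergence. Its time derivative vanishes at its zeros. Thus
\[
\int_{-\infty}^s(\partial_tz_\nu-\nu\partial_tF)=0\qquad\text{for all }s\notin O_\nu .
\]
Consequently, $\partial_tz_\nu=\nu\partial_tF$ a.e.\ outside $O_\nu$, and these two functions have the same mean on each component of $O_\nu$. Moreover, $\partial_tz_\nu$ is constant on each component, because $\partial_sz_\nu=1$ on the open subset $\{\nu\sigma>1\}$ of $I\times\R$.

Now $\partial_tF=-\jmath+\int_{-\infty}^sf$. The second term contributes at most $\nu\|f\|_{L^1}$ to $|\partial_tz_\nu|$. For the first term, we have $\nu^2\jmath^2\varrho\le(\nu\varrho)^2d_1^2\le d_1^2$ outside $O_\nu$. On a component $(s_1,s_2)$, \eqref{component} gives
\[
\Big(\frac\nu{s_2-s_1}\int_{s_1}^{s_2}\jmath\Big)^2\int_{s_1}^{s_2}\varrho=\frac{\big(\int_{s_1}^{s_2}\jmath\big)^2}{\int_{s_1}^{s_2}\varrho}\le\int_{s_1}^{s_2}d_1^2 .
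\]
Hence
\begin{equation}
\label{ztime}
\int|\partial_tz_\nu|^2\varrho\,ds\le2\|d_1\|_{L^2}^2+2\nu^2\|\varrho\|_{L^1}\|f\|_{L^1}^2 .
\end{equation}

\emph{Step 4. A signed average.} Fix a real function $\beta_0\in C_c^\infty((1,2))$ with $\int\beta_0(\tau)d\tau=1$ and $\int\tau\beta_0(\tau)d\tau=0$. Define
\[
z:=\int z_{\lambda\tau}\,\beta_0(\tau)\,d\tau .
\]
Then (a) follows from \eqref{znu}. Property (e) follows from \eqref{ztime}, Fubini's theorem, and Minkowski's inequality. By \eqref{znu},
\[
\partial_sz=G_0(\lambda\sigma)+\lambda\varrho\,G_1(\lambda\sigma),
\]
where
\[
G_0(y):=\int_{\{\tau y>1\}}\beta_0(\tau)\,d\tau,\qquad G_1(y):=\int_{\{\tau y\le1\}}\tau\beta_0(\tau)\,d\tau .
\]
Both functions are smooth and vanish for $y\le1/2$. For $y\ge1$ we have $G_0=1$ and $G_1=0$. So $\partial_sz$ is Lipschitz, and (b) holds. Under the hypothesis of (c), one of the two numbers $\lambda\Sigma(s,\pm2R)$ is at least $1$, which proves (c). Finally, \eqref{sigma} and $\varrho\le\sigma$ give
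\[
|\partial_s^2z|\varrho^{1/2}\lesssim\lambda(|\sigma'|+|\varrho'|)\varrho^{1/2}\one_{\{\lambda\sigma\le1\}}\lesssim\cM d_2\quad\text{a.e.},
\]
which proves (d).
\end{proof}

\subsection{A partition of unity adapted to the clusters}
\label{sec:partition}

In Sections \ref{sec:partition}--\ref{sec:sign}, $\bu$ is a regular solution on $I$. We fix parameters
\begin{equation}
\label{param}
0<\eta\le\eta_0,\qquad0<b\le\eta,\qquad a:=\eta b,\qquad\lambda:=4/b,
\end{equation}
where $\eta_0=\eta_0(\kappa)$ is small. We write $\eps=\eps(a,b)$, which is a function of $t$. We also fix $r_0>0$ such that
\begin{equation}
\label{r0}
\lambda(40r_0)^4\sup_{I\times\R^5}\rho\le\frac12 .
\end{equation}
This number only serves to make our sums finite, and no implicit constant depends on it.

Take $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. Define
\begin{gather*}
m(t,x,R):=\int\chi\Big(\frac{y-x}R\Big)\rho(t,y)\,dy,\\
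r(t,x):=\max\Big\{r_0,\ \sup_{R>0}\min\Big(R,\ \frac{m(t,x,R)}{4a}-R\Big)\Big\}.
\end{gather*}
Note that $r_0\le r\le\max\{r_0,M/(4a)\}$.

\begin{lemma}
\label{lem:radius}
The function $r$ has the following properties.
\begin{itemize}
\item[(a)] $\int_{B(x,R)}\rho\le8aR$ for all $R\ge r(t,x)$.
\item[(b)] If $r(t,x)>r_0$, then $B(x,r(t,x))\subset\Omega_a$.
\item[(c)] $|r(t,x)-r(t,y)|\le C_0|x-y|$ with an absolute constant $C_0\ge1$.
\item[(d)] $r(\cdot,x)$ is Lipschitz. At interior times where it is differentiable, we have $|\partial_tr(t,x)|\lesssim g(t,y)$ for all $y\in B(x,r(t,x))$.
\end{itemize}
\end{lemma}

\begin{proof}
If $m(t,x,R)>8aR$, then the same holds for some $R'>R$, and so $r(t,x)\ge R'>R$. This proves (a). Only $R\ge r_0$ matters in the definition of $r$, so $r(\cdot,x)$ is Lipschitz by \eqref{local}. If $r(t,x)=r_0$, then $r(t,y)\ge r(t,x)$ for all $y$, and $\partial_tr(t,x)=0$ if it exists.

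Suppose now that $r(t,x)>r_0$. The supremum is then attained at some $R\ge r(t,x)$, and $m(t,x,R)\ge4aR$. Let $y\in B(x,R)$. Then $B(x,2R)\subset B(y,3R)\subset B(x,4R)$. The first inclusion gives $\Theta(t,y)\ge4a/3$, which proves (b). By (a), we have $|\nabla_ym(t,y,R)|\lesssim a$ on $B(x,R)$. Hence $r(t,y)\ge r(t,x)-C_0|x-y|$. This is trivially true also for $|x-y|\ge R$, so (c) follows by symmetry. Finally, for all $t'\in I$,
\[
r(t',x)\ge r(t,x)-\frac1{4a}|m(t',x,R)-m(t,x,R)|.
\]
Letting $t'\to t$ from both sides and using \eqref{local} and (a), we obtain
\[
|\partial_tr(t,x)|\lesssim\frac1{aR}\int_{B(y,3R)}|\bu||\nabla\bu|\le\frac{g(t,y)}{aR}\int_{B(x,4R)}\rho\lesssim g(t,y).\qedhere
\]
\end{proof}

A \emph{cell} is a pair $q=(x_q,r_q)$ with $r_q\in2^{\Z}$ and $x_q\in r_q\Z^5$. We write $sB_q:=B(x_q,sr_q)$. Let $A:=80C_0$. Take $\beta\in C_c^\infty((1/2,8))$ with $0\le\beta\le1$ and $\beta=1$ on $[1,4]$, and set
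\[
w_q(t):=\beta\Big(\frac{r(t,x_q)}{Ar_q}\Big).
\]
We say that $q$ is \emph{active} at time $t$ if $w_q(t)>0$. Only finitely many radii $r_q$ are ever active. If $q$ is active, then $20B_q\subset B(x_q,r(t,x_q))$, and Lemma \ref{lem:radius} gives
\begin{equation}
\label{active}
\int_{20B_q}\rho\lesssim ar_q,\qquad\frac14<\frac{r(t,x)}{Ar_q}<9\quad\text{for }x\in20B_q .
\end{equation}
Thus the balls $20B_q$ of the active cells have bounded overlap, and any two of them which meet have comparable radii. Moreover, every $x$ lies in $2B_q$ for some $q$ with $w_q(t)=1$. To see this, choose $r_q$ with $r(t,x)/(Ar_q)\in[3/2,3]$ and take for $x_q$ a nearest lattice point.

Let $\chi_q(x):=\chi((x-x_q)/(10r_q))$. For each cell $q$ and each $i\in\{1,\dots,5\}$, we apply Lemma \ref{lem:line} to
\[
\varrho=\int_{\{x_i=s\}}\chi_q^2\rho,\qquad\jmath=\int_{\{x_i=s\}}\chi_q^2j_i,\qquad f=\int_{\{x_i=s\}}\nabla(\chi_q^2)\cdot j .
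\]
For $d_1$ and $d_2$ we take constant multiples of the $L^2$ norms of $\chi_q\nabla\bu$ and $\nabla(\chi_q\bu)$ on the hyperplane $\{x_i=s\}$. We call the resulting function $z_{q,i}$, and we put
\[
Z_q(t,x):=\big(z_{q,1}(t,x_1),\dots,z_{q,5}(t,x_5)\big),\qquad L_q(t):=\int_{20B_q}|\nabla\bu|^2 .
\]
We say that $q$ is \emph{effective} at time $t$ if it is active and $Z_q(t,\cdot)\not\equiv0$.

\begin{lemma}
\label{lem:Z}
If $q$ is active, then
\begin{gather}
|Z_q|\lesssim\min\{\eta r_q,M/b\},\qquad|\nabla Z_q|\lesssim1,\label{Z1}\\
\nabla Z_q=\Id\quad\text{on }\Omega_b\cap9B_q,\label{Z2}\\
\int_{10B_q}|\partial_tZ_q|^2\rho\lesssim L_q\quad\text{(for a.e.\ such $t$)}.\label{Z3}
\end{gather}
If $q$ is effective, then
\begin{equation}
\label{Z4}
20B_q\subset\Omega_a,\qquad\int_{10B_q}\big(r_q^{-2}+|\nabla^2Z_q|^2\big)\rho\lesssim L_q .
\end{equation}
Only finitely many cells are effective at some time in $I$.
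\end{lemma}

\begin{proof}
By \eqref{active}, we have $\|\varrho\|_{L^1}\lesssim\min\{ar_q,M\}$ and
\[
\|d_1\|_{L^2}^2\lesssim L_q,\qquad\|d_2\|_{L^2}^2\lesssim L_q+\frac a{r_q},\qquad\|f\|_{L^1}^2\lesssim\frac a{r_q}L_q .
\]
Since $\lambda a=4\eta$, parts (a) and (e) of Lemma \ref{lem:line} give \eqref{Z1} and \eqref{Z3}.

Let $x\in\Omega_b\cap9B_q$, and choose $R$ with $\int_{B(x,R)}\rho>bR$. If $R>r_q$, then $B(x,R)\subset B(x_q,8AR)$ and $8AR\ge r(t,x_q)$. Lemma \ref{lem:radius}(a) would then give $b<64Aa$, which is false for small $\eta_0$. So $R\le r_q$, and $\chi_q=1$ on $B(x,R)$. Hence $\lambda\int_{x_i-R}^{x_i+R}\varrho\ge\lambda bR=4R$ for each $i$. Lemma \ref{lem:line}(c) gives \eqref{Z2}.

Let $q$ be effective. By Lemma \ref{lem:line}(b), we have $\lambda\|\varrho\|_{L^\infty}>1/2$ for some $i$. By \eqref{r0} this forces $r_q>r_0$, so that $r(t,x_q)>r_0$. Lemma \ref{lem:radius}(b) gives $20B_q\subset\Omega_a$. Moreover,
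\[
\frac a{8\eta}<\|\varrho\|_{L^\infty}\le\|\partial_s\varrho\|_{L^1}\le\|\varrho\|_{L^1}^{1/2}\|d_2\|_{L^2}\lesssim(ar_qL_q)^{1/2}+a .
\]
For small $\eta_0$ this implies $a/r_q\lesssim L_q$. The rest of \eqref{Z4} now follows from \eqref{active} and Lemma \ref{lem:line}(d). The last assertion holds because $\Omega_a$ is bounded uniformly on $I$.
\end{proof}

We may assume that $|Z_q|\le r_q$ for active cells. Define
\[
\varphi_q(t,x):=w_q(t)\,\chi\Big(\frac{x-x_q-Z_q(t,x)}{3r_q}\Big),\qquad\theta_q:=\frac{\varphi_q}{\sum_{q'}\varphi_{q'}} .
\]
The function $\varphi_q$ is supported in $7B_q$ and equals $w_q$ on $2B_q$. Hence $1\le\sum_q\varphi_q\lesssim1$, and $\{\theta_q\}$ is a partition of unity. Each $\theta_q$ is Lipschitz on $I\times\R^5$, and $\nabla\theta_q(t,\cdot)$ is Lipschitz for each $t$. We also put
\[
V:=g+\sum_{q\text{ active}}\big(|\partial_tZ_q|+|\nabla^2Z_q|\big)\one_{7B_q}+\sum_{q\text{ effective}}r_q^{-1}\one_{7B_q}.
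\]

\begin{lemma}
\label{lem:theta}
The following hold for a.e.\ $t\in I$.
\begin{itemize}
\item[(a)] $\theta_q$ and $\theta_q\partial_tZ_q$ are constant on each cluster of $\Omega_b$.
\item[(b)] The sum of $\theta_q$ over the effective cells equals $1$ on $\Omega_b$.
\item[(c)] $\|V\|_\rho^2\lesssim L$.
\item[(d)] If $q$ is effective, then $|\nabla\theta_q|\lesssim r_q^{-1}$ and $|\partial_t\theta_q|+|\nabla^2\theta_q|\lesssim r_q^{-1}V$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{Z2}, every $\nabla\varphi_q$ vanishes on $\Omega_b$. So $\theta_q$ is constant on each cluster $U$. If this constant is not zero, then $q$ is active and $U\subset7B_q$. In this case $q$ is effective by \eqref{Z2}, which proves (b). Any two points $x,y\in U$ are joined by a compact path in $U$. This path remains in $\Omega_b$, and $q$ remains active, at all times $t'$ near $t$. Hence $Z_q(t',x)-Z_q(t',y)=x-y$ for these $t'$, and $\partial_tZ_q$ is constant on $U$. This proves (a).

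Part (c) follows from Lemma \ref{lem:max}, \eqref{Z3}, \eqref{Z4}, and bounded overlap. Here we use that $\nabla^2Z_q=0$ for active cells which are not effective.

Since $w_q\ge0$, we have $w_q'=0$ at almost every time when $q$ is not active. If $q$ is active, then Lemma \ref{lem:radius}(d) gives $|w_q'|\lesssim r_q^{-1}g$ on $7B_q$. Therefore
\[
r_q|\nabla\varphi_q|\lesssim1,\qquad r_q|\nabla^2\varphi_q|\lesssim r_q^{-1}+|\nabla^2Z_q|,\qquad r_q|\partial_t\varphi_q|\lesssim g+|\partial_tZ_q| .
\]
Overlapping active cells have comparable radii, so the quotient rule gives (d).
\end{proof}

\subsection{Construction of the virial functionals}

For a cell $q$ and a constant symmetric matrix $\Pi$, let
\[
D_q(t;\Pi):=\int\theta_q\,Z_q\cdot\Pi p,\qquad P_q(t):=\int\theta_q\,p .
\]
We define
\begin{equation}
\label{min}
\Psi_q(t):=\min_{|e|=1}\Big\{D_q(t;\Pi_e)+\sqrt\eta\,r_q|\Pi_eP_q(t)|\Big\}
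\end{equation}
and
\[
J_0(t):=\sum_q\Psi_q(t),\qquad J_1(t):=\sum_qD_q(t;\Id).
\]
The penalty in \eqref{min} is nonnegative and vanishes for some $e$. Hence
\begin{equation}
\label{Psi}
|\Psi_q|\le\int\theta_q|Z_q||p| .
\end{equation}
In particular, only the effective cells contribute to $J_0$ and $J_1$. So both are finite sums of Lipschitz functions on $I$.

From now on, sums over $q$ at a given time run over the cells which are effective at that time. For each of them we choose a minimizer $e_q$ in \eqref{min} and write $\Pi_q:=\Pi_{e_q}$. No regularity of $e_q$ in $t$ is needed. The \emph{transverse kinetic energy} is
\[
L_\perp:=\sum_q\int_{\Omega_b}\theta_q\tr(\Pi_q\ell).
\]
By Lemma \ref{lem:theta}(b),
\begin{equation}
\label{parallel}
L-L_\perp=\sum_q\int_{\Omega_b}\theta_q\,e_q\cdot\ell e_q+\int_{\R^5\setminus\Omega_b}\tr\ell\ \ge\ \sum_q\int\theta_q\,e_q\cdot\ell e_q\ \ge0 .
\end{equation}
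The next lemma says that $e_q$ is almost parallel to the momenta of the clusters seen by $q$.

\begin{lemma}
\label{lem:align}
For a.e.\ $t\in I$, we have $\displaystyle\sum_q\int\theta_q|\Pi_q\xi_b|^2\rho\lesssim\frac{\eps^2}L$.
\end{lemma}

\begin{proof}
Let $q$ be effective, and assume $m_q:=\int\theta_q\rho>0$. By \eqref{min}, \eqref{Psi}, and \eqref{Z1},
\[
\sqrt\eta\,r_q|\Pi_qP_q|\le2\int\theta_q|Z_q||p|\lesssim\eta r_q\int\theta_q|\bu||\nabla\bu| .
\]
Hence $|\Pi_qP_q|^2/m_q\lesssim\eta\int\theta_q|\nabla\bu|^2$. By Lemma \ref{lem:theta}(a), we have $P_q=\int\theta_q\xi_b\rho$. So $P_q/m_q$ is the mean of $\xi_b$ for the measure $\theta_q\rho\,dx$, and it is the best constant approximation of $\xi_b$ in $L^2$ of this measure. On the other hand, $\xi_a$ is constant on the ball $7B_q\subset\Omega_a$. Therefore
\begin{align*}
\int\theta_q|\Pi_q\xi_b|^2\rho&=\int\theta_q\Big|\Pi_q\Big(\xi_b-\frac{P_q}{m_q}\Big)\Big|^2\rho+\frac{|\Pi_qP_q|^2}{m_q}\\
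&\le\int\theta_q|\xi_b-\xi_a|^2\rho+C\eta\int\theta_q|\nabla\bu|^2 .
\end{align*}
We sum over $q$ and recall \eqref{eps}.
\end{proof}

\begin{proposition}[Virial inequalities]
\label{prop:virial}
We have $|J_0|+|J_1|\lesssim b^{-1}M^{3/2}L^{1/2}$ on $I$. For a.e.\ $t\in I$,
\begin{align}
J_0'&\le2(L_\perp+N)+C\eps,\label{J0}\\
J_1'&\le2K+C\sqrt{L(L-L_\perp)}+C\eps.\label{J1}
\end{align}
\end{proposition}

\begin{proof}
The first bound follows from \eqref{Psi} and \eqref{Z1}. A Lipschitz function has zero derivative a.e.\ on its zero set. So, for a.e.\ $t$, only the cells which are effective at time $t$ contribute to $J_0'(t)$ and $J_1'(t)$. Let $q$ be such a cell, and set
\[
\eps_q:=\sqrt\eta\int_{7B_q}V|\bu||\nabla\bu|+\int_{7B_q\setminus\Omega_b}\big(h+V|\bu||\nabla\bu|\big).
\]
The balls $7B_q$ lie in $\Omega_a$ and have bounded overlap. By Lemmas \ref{lem:max} and \ref{lem:theta}(c),
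\begin{equation}
\label{sumerr}
\sum_q\eps_q\lesssim\sqrt\eta\,L+\sqrt L\Big(\int_{\Omega_a\setminus\Omega_b}h\Big)^{1/2}\le\eps .
\end{equation}
Since $b\le\eta$, Lemma \ref{lem:max} also gives
\begin{equation}
\label{outside}
|n|\lesssim\sqrt\eta\,h\quad\text{outside }\Omega_b .
\end{equation}

Let $\Pi$ be a constant orthogonal projection. We apply \eqref{virial} to $Y=\theta_q\Pi Z_q$. By linearity, the exceptional set of times can be taken independent of $\Pi$. On the open set $\Omega_b$ we have $\nabla Y=\theta_q\Pi$ and $\nabla^2Y=0$, by \eqref{Z2} and Lemma \ref{lem:theta}(a). On $7B_q$, \eqref{Z1} and Lemma \ref{lem:theta}(d) give
\[
|\nabla Y|\lesssim1,\qquad|\nabla^2Y|\lesssim V,\qquad|\partial_t\theta_q||Z_q|\lesssim\eta V .
\]
Finally, $\theta_q\Pi\partial_tZ_q$ belongs to $\cH_b$, so $p$ may be replaced by $\rho\xi_b$ when it is paired with this field. Using \eqref{pointwise} and \eqref{outside}, we obtain
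\begin{equation}
\label{Dq}
\partial_tD_q(t;\Pi)=\int_{\Omega_b}\theta_q\Big(2\tr(\Pi\ell)+\frac{\tr\Pi}2\,n\Big)+\int\theta_q\,(\partial_tZ_q\cdot\Pi\xi_b)\,\rho+O(\eps_q).
\end{equation}
Next we apply \eqref{virial} to $\theta_q$ times a constant vector. Since $\nabla\theta_q=0$ on $\Omega_b$, Lemma \ref{lem:theta}(d) gives
\begin{equation}
\label{Pq}
\sqrt\eta\,r_q|P_q'|\lesssim\eps_q .
\end{equation}

We now prove \eqref{J0}. The vector $e_q$ chosen at time $t$ is a competitor in \eqref{min} at later times. Therefore
\[
\Psi_q'(t)\le\partial_tD_q(t;\Pi)\big|_{\Pi=\Pi_q}+\sqrt\eta\,r_q|P_q'(t)| .
\]
We sum over $q$ and use \eqref{sumerr}, \eqref{Dq}, and \eqref{Pq}. Since $\tr\Pi_q=4$, the first terms of \eqref{Dq} add up to
\[
2L_\perp+2\int_{\Omega_b}n=2(L_\perp+N)+O(\sqrt\eta\,L),
\]
by Lemma \ref{lem:theta}(b) and \eqref{outside}. The second terms add up to at most
\[
\|V\|_\rho\Big(\sum_q\int\theta_q|\Pi_q\xi_b|^2\rho\Big)^{1/2}\lesssim\eps,
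\]
by Lemma \ref{lem:align}. This proves \eqref{J0}.

For \eqref{J1} we take $\Pi=\Id$. The first terms of \eqref{Dq} add up to at most $2L+\frac52N+C\sqrt\eta\,L=2K+C\sqrt\eta\,L$. The second terms add up to at most $\|V\|_\rho(\sum_q\int\theta_q|\xi_b|^2\rho)^{1/2}$. We split $|\xi_b|^2=|\Pi_q\xi_b|^2+(e_q\cdot\xi_b)^2$ and apply Lemma \ref{lem:align} to the first part. For the second part, the Cauchy--Schwarz inequality on each cluster, \eqref{pointwise}, and \eqref{parallel} give
\[
\sum_q\int\theta_q(e_q\cdot\xi_b)^2\rho\le\sum_q\int\theta_q\frac{(e_q\cdot p)^2}\rho\lesssim L-L_\perp .
\]
This proves \eqref{J1}.
\end{proof}

\subsection{Negativity of the transverse virial}
\label{sec:sign}

We always have $L_\perp+N\le E$. To reach positive energies, we apply \eqref{GN2} on each cluster.

\begin{proposition}
\label{prop:sign}
Let $(\omega,c)$ be admissible and let $\gamma,\Gamma>0$. Assume that
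\begin{equation}
\label{quantwell}
S\le\mu-\gamma,\qquad Q>3\mu,\qquad M\le\Gamma,\qquad E\le\Gamma
\end{equation}
on $I$, and that $b\le\eta e^{-1/\eta}$. Then, for a.e.\ $t\in I$,
\[
L_\perp+N\le-\gamma+C_*\eps .
\]
Here and below, $C_*$ denotes constants depending only on $\kappa,\omega,c,\gamma$, and $\Gamma$.
\end{proposition}

\begin{proof}
Let
\[
\zeta:=\min\Big\{1,\ \eta\max\Big\{0,\log\frac\Theta{2b}\Big\}\Big\}.
\]
This is a Lipschitz function with compact support in $\Omega_b$. It equals $1$ where $\Theta\ge2\eta$, and $|\nabla\zeta|\le2\eta g$ by Lemma \ref{lem:max}. For each cluster $U$ of $\Omega_b$, put $\bw_U:=\one_U\zeta\bu\in H^1\times H^1$. Only finitely many of these are nonzero. By Lemma \ref{lem:max},
\begin{equation}
\label{Nsplit}
|N|\le\sum_U|N(\bw_U)|+C\sqrt\eta\,L .
\end{equation}
On $U$, the densities of $\bw_U$ are $\zeta^2\rho$, $\zeta^2p$, and $\zeta^2\ell+O(\eta h)$.

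Let $\theta_{q,U}$ be the value of $\theta_q$ on $U$, so that $\sum_q\theta_{q,U}=1$. Choose $e_{q,U}\in\{e_q,-e_q\}$ with $e_{q,U}\cdot\xi_b\ge0$ on $U$, and set
\[
X_U:=\sum_q\theta_{q,U}\Lambda_{e_{q,U}}(\bw_U)\ge0,\qquad Y_U:=\sum_q\theta_{q,U}L^\perp_{e_q}(\bw_U)\ge0 .
\]
We take the geometric mean of the inequalities \eqref{GN2} for $e=e_{q,U}$ with the weights $\theta_{q,U}$. The arithmetic--geometric mean inequality then yields
\begin{equation}
\label{NU}
|N(\bw_U)|\le(X_U/\mu)^{1/2}Y_U .
\end{equation}
Clearly $\sum_UY_U\le L_\perp+C\eta L$. To estimate $X_U$, note that $c\cdot\xi_b\le|c|\,e_{q,U}\cdot\xi_b+|c||\Pi_q\xi_b|$ on $U$, and that $\int_Up=\int_U\xi_b\rho$. By the first inequality in \eqref{positive}, we may drop the factor $\zeta^2$. Hence
\begin{align*}
\Lambda_{e_{q,U}}(\bw_U)&\le\int_U\big(e_q\cdot\ell e_q+\omega\rho-|c|\,e_{q,U}\cdot p+C\eta h\big)\\
&\le\int_U\big(e_q\cdot\ell e_q+\omega\rho-c\cdot p+|c||\Pi_q\xi_b|\rho+C\eta h\big).
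\end{align*}
We multiply by $\theta_{q,U}$ and sum. Using Lemma \ref{lem:align}, and the second inequality in \eqref{positive} outside $\Omega_b$, we get
\[
\sum_UX_U\le Q-L_\perp+C|c|(M/L)^{1/2}\eps+C\eta L .
\]
By Lemma \ref{lem:trap}, $M/L\le C_*$. Thus \eqref{Nsplit} and \eqref{NU} give, with $\eps'=C_*\eps$,
\[
|N|\le(X/\mu)^{1/2}Y+\eps',\qquad X:=Q-L_\perp+\eps'\ge0,\qquad Y:=L_\perp+\eps' .
\]

Suppose first that $3\eps'\le\gamma$. Put $s:=(X/\mu)^{1/2}$. Since $Q=X+Y-2\eps'$,
\[
\mu s^2+(1-s)Y\le S+3\eps'\le\mu .
\]
If $s<1$, this gives $Y\le\mu(1+s)$. Then $Q\le X+Y\le\mu(1+s+s^2)<3\mu$, which contradicts \eqref{quantwell}. So $X\ge\mu$, and
\[
L_\perp+N=S-X+\eps'\le-\gamma+\eps' .
\]
If $3\eps'>\gamma$, we simply use $L_\perp+N\le E\le\Gamma\le-\gamma+3(\Gamma+\gamma)\eps'/\gamma$.
\end{proof}

\subsection{Proof of the main results}

Let $\bu$ be a regular solution on $I$. We have $2K=\frac52E-\frac12L$ and $L_\perp+N=E-(L-L_\perp)$. By Proposition \ref{prop:virial} and Young's inequality, there is $C_3=C_3(\kappa)>0$ such that
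\[
J_1'\le\frac52E-\frac14L+2C_3(L-L_\perp)+C\eps,\qquad J_0'\le2E-2(L-L_\perp)+C\eps .
\]
With $C_4:=\frac52+2C_3$, we obtain
\begin{equation}
\label{combined}
(J_1+C_3J_0)'\le C_4E-\frac14L+C\eps .
\end{equation}
Now let $k_0:=\lceil1/\eta\rceil$ and $a_k:=\eta^{k_0+1-k}e^{-1/\eta}$ for $0\le k\le k_0$. Each pair $(a,b)=(a_{k-1},a_k)$ satisfies \eqref{param} and $b\le\eta e^{-1/\eta}$. Let $\overline J$ and $\overline J_0$ be the averages of $J_1+C_3J_0$ and $J_0$ over these $k_0$ pairs. They are Lipschitz on $I$, and
\begin{equation}
\label{Jbound}
|\overline J|+|\overline J_0|\le C(\kappa,\eta)M^{3/2}L^{1/2}.
\end{equation}
By \eqref{combined} and Lemma \ref{lem:average}, there is $\eta_1=\eta_1(\kappa)\in(0,\eta_0]$ such that
\begin{equation}
\label{Jbar}
\overline J{}'\le C_4E-\frac18L\quad\text{a.e.\ on }I,\qquad\text{if }\eta\le\eta_1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
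By approximation, it suffices to prove \eqref{apriori} for a regular solution on a compact interval $I$ containing the support of $\alpha$. Take $\eta=\eta_1$. We multiply \eqref{Jbar} by $\alpha^2$, integrate by parts, and use \eqref{Jbound}. This gives
\begin{align*}
\frac18\int\alpha^2L&\le C_4E\int\alpha^2+2\int\alpha\alpha'\overline J\\
&\le C_4E\int\alpha^2+\frac1{16}\int\alpha^2L+CM^3\int(\alpha')^2,
\end{align*}
which is \eqref{apriori}. If $T_+=\infty$, let $t\ge1$ and $T>0$. Take $\alpha$ equal to $1$ on $[t,t+T]$, equal to $0$ outside $[t-1,t+T+1]$, and affine in between. The last two assertions follow by taking $T=1$, and by letting $T\to\infty$ with $t=1$.
\end{proof}

The blow-up theorems follow from a uniform bound on the lifespan.

\begin{proposition}
\label{prop:life}
Let $(\omega,c)$ be admissible and let $\gamma,\Gamma>0$. If $\bu_0\in H^1\times H^1$ satisfies \eqref{quantwell}, then $T_++T_-\le C_*$.
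\end{proposition}

\begin{proof}
First let $\bu$ be a regular solution on a compact interval $I\ni0$. By Lemma \ref{lem:trap}, \eqref{quantwell} holds on $I$ and $L\ge1/C_*$. By \eqref{J0}, Proposition \ref{prop:sign}, and Lemma \ref{lem:average},
\[
\overline J{}_0'\le-2\gamma+C_*\sqrt\eta\,L\quad\text{a.e.},
\]
where $C_*$ does not depend on $\eta$. Set
\[
J:=\overline J+\frac{C_4\Gamma}{2\gamma}\,\overline J_0 .
\]
Since $E\le\Gamma$, \eqref{Jbar} gives $J'\le-\frac18L+C_*\sqrt\eta\,L$. We now fix $\eta\le\eta_1$, depending only on $\kappa,\omega,c,\gamma$, and $\Gamma$, such that $J'\le-L/16$. By \eqref{Jbound} and the lower bound on $L$, we have $1+J^2\le C_*L$. Therefore
\[
(\arctan J)'\le-1/C_*\quad\text{a.e.\ on }I .
\]
Since $\arctan$ is bounded, $|I|\le C_*$.

For general data, let $I\ni0$ be a compact subinterval of the lifespan. A regular solution on $I$ which is sufficiently close to $\bu$ satisfies \eqref{quantwell} with $\gamma/2$ and $2\Gamma$ in place of $\gamma$ and $\Gamma$. Hence $|I|\le C_*$ again.
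\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boost} and Corollary \ref{cor:inst}]
Condition \eqref{well} implies \eqref{quantwell} for some $\gamma$ and $\Gamma$, so the theorem follows from Proposition \ref{prop:life}. A minimizer $\Phi$ has $Q(\Phi)=3\mu$ and $N(\Phi)=-2\mu$. For $s>1$ we get
\[
Q(s\Phi)=3\mu s^2>3\mu,\qquad S(s\Phi)=(3s^2-2s^3)\mu<\mu .
\]
Thus $s\Phi$ satisfies \eqref{well}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The scaling of \eqref{NLS} preserves $ME$, the sign of $K$, and $(T_++T_-)/M^2$. So we may assume $M(\bu_0)=\cE^{1/2}$. Then $E(\bu_0)\le(1-\delta)\cE^{1/2}$, and Lemma \ref{lem:ground} gives
\[
S_{1,0}(\bu_0)\le\mu_{1,0}-\delta\cE^{1/2},\qquad Q_{1,0}(\bu_0)=L(\bu_0)+M(\bu_0)>6\cE^{1/2}=3\mu_{1,0}.
\]
We apply Proposition \ref{prop:life} with $(\omega,c)=(1,0)$, $\gamma=\delta\cE^{1/2}$, and $\Gamma=\cE^{1/2}$. These numbers depend only on $\kappa$ and $\delta$, which gives the bound on the lifespan. Finally, if $\bu_0\ne0$ and $E(\bu_0)\le0$, then $K(\bu_0)=\frac54E(\bu_0)-\frac14L(\bu_0)<0$.
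\end{proof}

\end{document}
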